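\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\def\ZZ{{\mathbb Z}}
\def\QQ{{\mathbb Q}}
\def\CC{{\mathbb C}}
\def\FF{{\mathbb F}}
\def\PP{{\mathbb P}}
\def\GG{{\mathbb G}}
\def\Aff{{\mathbb A}}
\def\fM{{\mathfrak M}}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{lemmaA}{Lemma A}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\begin{document}

\title[Smooth Artin stacks and prestable curves]{The cohomology ring of a
smooth Artin stack and Hilbert series for prestable curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

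\begin{abstract}
For a smooth complex Artin stack of finite type, with separated diagonal and
affine stabilizers, we exhibit finitely many algebraic classes over which the
integral cohomology is a finite module and the Chow ring is generated in
bounded degree. The stack need not be a global quotient. We then answer two
questions of Bae and Schmitt about the stack $\fM_{0,n}$ of prestable curves of
genus zero. Every open substack of finite type has a finitely generated
rational Chow ring. The Hilbert series of an open union of strata is rational
if its dual trees have boundedly many leaves, but not in general. In
particular, the Hilbert series of $\fM_{0,n}$ itself is not rational for
any $n$.
\end{abstract}

\maketitle

\section*{Introduction}

The cohomology of an Artin stack is usually nonzero in infinitely many degrees,
so that its finite generation as a ring is a real question. For classifying
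spaces the answer is due to Venkov \cite{venkov} and Evens \cite{evens}.
Quillen \cite{quillen} treated equivariant cohomology, and Illusie and Zheng
\cite{iz} the \'etale cohomology of quotient stacks. Totaro \cite{totaro}
showed that the Chow ring of a classifying space is generated in bounded
degree. For a quotient by a linear group, the starting point is always a
faithful representation, whose Chern classes generate a ring over which
everything else is finite. A stack with affine stabilizers is stratified by
such quotients \cite{kresch}, but the vector bundles on the strata need not
extend to the whole stack.

This difficulty is present already for the stacks $\fM_{g,n}$ of prestable
curves: the locus of genus zero curves with at most two nodes is not a quotient
stack \cite{kresch2}. Fulghesu \cite{fulghesu} computed the rational Chow ring
of the locus in $\fM_{0,0}$ with at most three nodes, and Oesinghaus
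\cite{oesinghaus} those of the semistable loci in $\fM_{0,2}$ and $\fM_{0,3}$.
Bae and Schmitt \cite{bs1,bs2} found additive generators and relations for all
$\fM_{0,n}$. In the introduction of \cite{bs2} they ask two questions about an
open substack $U\subseteq\fM_{0,n}$ which is a union of strata. Is the rational
Chow ring of $U$ finitely generated when $U$ is of finite type (Question 1)? Is
its Hilbert series a rational function for every $U$ (Question 2)?

We show that on a smooth stack the missing vector bundle can be replaced by
cycles. Take the classes of the closures of the strata, together with
extensions of the Chern classes of a faithful bundle on the open stratum.
Theorem \ref{main} states that the integral cohomology is a finite module over
the ring generated by these classes, and that the Chow ring is generated over
them in bounded degree. Thus \emph{every smooth stack of finite type with
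separated diagonal and affine stabilizers has a finitely generated cohomology
ring}. Quillen's formula for the order of growth of the Betti numbers extends
to these stacks as well. Examples show that smoothness and the two conditions
on the diagonal are all needed.

As in Quillen's work, it is enough to test the classes on diagonalizable
subgroups $D$ of the stabilizers. At a given point the closures of the strata
may be singular, and their classes may restrict to zero. We therefore deform
the point, together with $D$, to a general point of its fixed locus. This does
not change the restriction of any class. At the new point, $D$ has no
invariants in the normal space of the stratum, and the class of that stratum
restricts to an Euler class which becomes invertible after localization.

For curves, the relevant cycles are the loci with at least $j$ nodes. Theorem
\ref{curves} answers Question 1 affirmatively, with an explicit Noether
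normalization for the stack of curves with at most $e$ nodes. The answer to
Question 2 is negative. Theorem \ref{leaves} locates the failure: all open
unions of strata in $U$ have rational Hilbert series if and only if the dual
trees occurring in $U$ have a bounded number of leaves. Theorem \ref{whole}
shows that the Hilbert series of $\fM_{0,n}$ has a branch point, at a place
independent of $n$.

The first section contains the general finiteness theorem, and the second its
application to prestable curves. The third is devoted to Hilbert series. There
we group the boundary strata so that the criterion of Atiyah and Bott
\cite{ab}, used by Fulghesu for at most three nodes, applies to any number of
nodes. The resulting sum over trees is evaluated by a recursion of the kind
used by Getzler and Pandharipande \cite{gp} for stable maps. The Appendix
analyzes this recursion, following Otter's method for counting trees
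\cite{otter}.

\section{The finiteness theorem for a smooth stack}

We work over $\CC$, except when counting points in Section \ref{count}. As in
\cite{lmb}, the diagonal of a stack is required to be separated and
quasi-compact.

\begin{definition}
A stack $X$ will be called \emph{admissible} if it is smooth, equidimensional
and of finite type, and has affine stabilizers. A \emph{stratification} of $X$
is a chain of open substacks
$\emptyset=X_{-1}\subset X_0\subset\dots\subset X_m=X$ whose reduced
differences $S_i=X_i\setminus X_{i-1}$, the strata, are nonempty, smooth and
equidimensional.
\end{definition}

Every admissible stack has a stratification by quotients $[Y/GL_r]$ with $Y$
quasi-affine (\cite{kresch}, Proposition 3.5.9, and \cite{hr}, Proposition 2.6,
combined with generic smoothness).

\begin{notation}
Let $\Lambda$ be $\ZZ$ or $\QQ$. We write $A^*(X)$ for the Chow ring of
\cite{kresch} and $H^*(X)$ for singular cohomology, both with coefficients in
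$\Lambda$, and $h^*$ for either of them. On admissible stacks both theories
have pullbacks, Chern classes and push-forwards along projective morphisms.
Push-forwards satisfy the projection formula and commute with smooth base
change. For a smooth closed substack $\iota:S\to X$ with normal bundle $N$ we
have $\iota^*\iota_*a=c_{top}(N)\,a$, and the sequence
\begin{equation}\label{excision}
h^*(S)\xrightarrow{\ \iota_*\ } h^*(X)\longrightarrow h^*(X\setminus S)
\end{equation}
is exact, the second map being onto if $h^*=A^*$. On quotient stacks these are
the usual equivariant theories, related by a cycle map compatible with all the
operations above \cite{eg}.

If $D$ is a diagonalizable group with character group $\hat D$, we identify a
character with its first Chern class. For a smooth variety $Z$,
\begin{equation}\label{kunneth}
A^*(Z\times BD)=A^*(Z)\otimes_{\ZZ}\Sym\hat D .
\end{equation}
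\end{notation}

\subsection{The reduction to diagonalizable groups.}

\begin{lemma}\label{nilpotent}
a) Let $S_0,\dots,S_m$ be the strata of a stratification of $X$. If
$a_i\in h^*(X)$ restricts to zero on $S_i$ for each $i$, then
$a_0\cdots a_m=0$.

b) Let $Z$ be a smooth connected variety. The restriction
$h^*(Z\times BD)\to h^*(BD)$ at a closed point $z\in Z$ is independent of $z$,
and the elements of its kernel are nilpotent.
\end{lemma}

\begin{proof}
a) By induction $a_0\cdots a_{m-1}$ vanishes on $X_{m-1}$, so it equals
$\iota_*b$ for some $b\in h^*(S_m)$. Its product with $a_m$ is
$\iota_*(b\cdot\iota^*a_m)=0$.

b) For Chow rings this follows from (\ref{kunneth}). In cohomology, the first
claim is homotopy invariance. For the second, cover $Z$ by finitely many open
sets $O$, in the classical topology, whose inclusions in $Z$ are
null-homotopic. An element of the kernel vanishes on each $O\times BD$, so a
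power of it is zero.
\end{proof}

\begin{definition}
Let $R\subseteq h^*(X)$ be a $\Lambda$-subalgebra generated by finitely many
homogeneous classes of positive degree, the degrees being even if $h^*=H^*$. We
say that $R$ \emph{detects stabilizers} if, for every diagonalizable group $D$
and every representable morphism $BD\to X$, the characters of $D$ are integral
over $R$ as elements of $h^*(BD)$.
\end{definition}

\begin{proposition}\label{criterion}
Let $X$ be admissible, and assume that $R\subseteq h^*(X)$ detects stabilizers.
If $h^*=H^*$, then $H^*(X)$ is a finite $R$-module. If $h^*=A^*$, then $A^*(X)$
is generated as an $R$-module by elements of bounded degree.
\end{proposition}

\begin{proof}
Stratify $X$ by quotients $S=[Y/GL_r]$ with $Y$ quasi-affine. The maps in
(\ref{excision}) are $R$-linear and $R$ is Noetherian. It is therefore enough
to prove the assertion for each of the $R$-modules $h^*(S)$.

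Let $c_1,\dots,c_r\in h^*(S)$ be the Chern classes of the standard
representation. The module $H^*(S)$ is finite over $\Lambda[c_1,\dots,c_r]$, by
the spectral sequence of the fibration $Y\to S\to BGL_r$. The module $A^*(S)$
is generated over this ring in degrees at most $\dim Y$, because
$A^*(S)/(c_1,\dots,c_r)=A^*(Y)$. These are the arguments of \cite{venkov} and
\cite{totaro}. It remains to show that the $c_j$ are integral over $R$.

Let $T\subset GL_r$ be the diagonal torus. By the splitting principle, $h^*(S)$
embeds in $h^*([Y/T])$, where the $c_j$ become polynomials in characters of
$T$. So it suffices to show that each $\chi\in\hat T$ is integral over $R$ in
$h^*([Y/T])$.

Every nonempty reduced $T$-invariant subscheme of $Y$ has a nonempty invariant
open subset of the form $Z\times T/D$, with trivial action on $Z$
(\cite{thomason}, Proposition 4.10). Hence $[Y/T]$ has a stratification by
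stacks $Z_i\times BD_i$, with $Z_i$ smooth and connected. Choose $z_i\in Z_i$.
The morphism $\{z_i\}\times BD_i\to X$ is representable, so there is a monic
$P_i\in R[x]$ such that $P_i(\chi)$ vanishes on $\{z_i\}\times BD_i$. By Lemma
\ref{nilpotent} b), after replacing $P_i$ by a power we may assume that
$P_i(\chi)$ vanishes on $Z_i\times BD_i$. Then $\prod_iP_i(\chi)=0$ by Lemma
\ref{nilpotent} a).
\end{proof}

\subsection{The deformation to a general fixed point.}

We use the following case of the slice theorem of Alper, Hall and Rydh
\cite{ahr}. Let $X$ be admissible and let $D$ be a reductive subgroup of the
stabilizer of a point $x\in X(\CC)$. Then there are a smooth affine $D$-scheme
$V$, a fixed point $w\in V$, and a smooth morphism
\begin{equation}\label{chart}
[V/D]\longrightarrow X
\end{equation}
which sends $w$ to $x$ and induces the given inclusion of stabilizers.

\begin{lemma}\label{deform}
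Let $X$ be admissible, with strata $S_0,\dots,S_m$, and let $N_i$ be the normal
bundle of $S_i$. Let $D$ be a nontrivial diagonalizable group and $f:BD\to X$ a
representable morphism. Then there exist an index $i$ and a morphism
$f':BD\to S_i$ such that:
\begin{enumerate}
\item $f$ and $f'$ induce the same homomorphism $A^*(X)\to A^*(BD)$;
\item $f'$ maps $D$ nontrivially to the stabilizer of its image;
\item the representation $f'^*N_i$ of $D$ has no nonzero invariants.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a chart (\ref{chart}) for $f$. Let $W$ be the connected component of the
fixed locus $V^D$ containing $w$. It is smooth, and $T_vW=(T_vV)^D$ for
$v\in W$. The composition $W\times BD\to[V/D]\to X$ is a family of morphisms
$f_v:BD\to X$ with $f_w=f$. All of them satisfy (1), by Lemma
\ref{nilpotent} b).

An element $d\neq1$ of $D$ defines a section over $W$ of the pullback of the
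inertia stack of $X$. Since the diagonal of $X$ is separated, this section
agrees with the identity on a closed subset of $W$. That subset does not
contain $w$, so (2) holds for general $v$.

The preimages $V_i\subseteq V$ of the strata are smooth, invariant and locally
closed. One of them contains a dense open subset of $W$. For $v$ in this
subset, $f_v$ factors through $S_i$ and $(T_vV)^D=T_vW\subseteq T_vV_i$. By
complete reducibility, $f_v^*N_i=T_vV/T_vV_i$ has no invariants. We take
$f'=f_v$ for general $v$.
\end{proof}

\begin{notation}
Let $X$ be a connected admissible stack with strata $S_0,\dots,S_m$. Then $S_i$
has positive codimension for $i>0$. Let $E$ be a vector bundle of rank $r\ge0$
on $S_0$ with the following property.
\begin{itemize}
\item[$(*)$] If $\Lambda=\ZZ$, no nontrivial diagonalizable subgroup of a
stabilizer of $S_0$ acts trivially on the fibre of $E$. If $\Lambda=\QQ$, no
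nontrivial torus does.
\end{itemize}
Such data always exist: take $S_0=[Y/GL_r]$ and the standard representation.

Resolution of singularities is functorial for smooth morphisms \cite{kollar},
and so applies to stacks. For $i>0$, let $\delta_i\in h^*(X)$ be the
push-forward of $1$ from a resolution of the closure of $S_i$. Extend $E$ to a
coherent sheaf on $X$, and resolve the closure of $S_0$ in the Grassmannian of
rank $r$ quotients of this sheaf. We obtain a projective morphism
$\pi:X'\to X$, which is an isomorphism over $S_0$, and a bundle $E'$ on $X'$
extending $E$. Set $\gamma_j=\pi_*c_j(E')$ for $1\le j\le r$. Then
\begin{equation}\label{restrictions}
\delta_i|_{S_i}=c_{top}(N_i),\qquad \gamma_j|_{S_0}=c_j(E).
\end{equation}
\end{notation}

\begin{theorem}\label{main}
Let $X$ be a connected admissible stack, and let $R\subseteq h^*(X)$ be the
$\Lambda$-subalgebra generated by $\delta_1,\dots,\delta_m$ and
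$\gamma_1,\dots,\gamma_r$. Then $R$ detects stabilizers. Consequently:

a) $A^*(X)$ is generated as an $R$-module by elements of bounded degree. Here
the $\gamma_j$ may be replaced by any classes in $A^j(X)$ which restrict to
$c_j(E)$.

b) $H^*(X)$ is a finite $R$-module. In particular, $H^*(X,\ZZ)$ is a finitely
generated ring.
\end{theorem}

\begin{proof}
First let $h^*=A^*$. Let $f:BD\to X$ be representable, and let $Q$ be the
quotient of $A^*(BD)=\Lambda\otimes\Sym\hat D$ by the ideal generated by the
$f^*\delta_i$ and $f^*\gamma_j$. We claim that every character is nilpotent in
$Q$. Then $Q$ is a finite $\Lambda$-module, and $A^*(BD)$ is finite over $R$ by
the graded Nakayama lemma, as required.

If the claim fails, there is a ring homomorphism $\theta$ from $A^*(BD)$ to a
field which kills all $f^*\delta_i$ and $f^*\gamma_j$, but not all characters.
Let $K\subset\hat D$ be the subgroup of characters killed by $\theta$, and let
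$D'\subseteq D$ be the subgroup with character group $\hat D/K$. It is
nontrivial. If $\Lambda=\QQ$ it is a torus, since $\hat D/K$ embeds in a field
of characteristic zero. The homomorphism $\theta$ factors through
$A^*(BD')=A^*(BD)/(K)$, and
$$\theta(\chi)\neq0\quad\text{for every nontrivial character $\chi$ of $D'$.}$$

Apply Lemma \ref{deform} to $BD'\to X$, to obtain $f':BD'\to S_i$. By (1),
$\theta$ kills the pullbacks under $f'$ of all the generators of $R$. We now
use (\ref{restrictions}). If $i>0$, then $f'^*\delta_i$ is the product of the
weights of $f'^*N_i$. These are nontrivial by (3), so
$\theta(f'^*\delta_i)\ne0$, a contradiction. If $i=0$, let
$\chi_1,\dots,\chi_r$ be the weights of $f'^*E$. By (2) and $(*)$ one of them
is nontrivial, and
$$1+\sum_j\theta(f'^*\gamma_j)z^j=\prod_j\big(1+\theta(\chi_j)z\big)\neq1,$$
again a contradiction. This proves the claim. Only (\ref{restrictions}) was
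used about the $\gamma_j$.

Now let $h^*=H^*$. A representable morphism $f:BD\to X$ factors through a chart
(\ref{chart}). By smooth base change, the pullbacks of $\delta_i$ and
$\gamma_j$ to $[V/D]$ are push-forwards of Chern classes along projective
morphisms of quotient stacks, by the same formulas in both theories. Hence the
cycle map of $BD$ sends the Chow classes $f^*\delta_i$, $f^*\gamma_j$ to their
cohomological counterparts. It therefore carries the integral equations found
above to integral equations in $H^*(BD)$.

Statements a) and b) follow from Proposition \ref{criterion}.
\end{proof}

Chow groups of smooth varieties need not be finitely generated, so a) cannot be
improved to finite generation in general. The next statement is due to Quillen
\cite{quillen} in the equivariant case.

\begin{corollary}
Let $X$ be admissible and let $k$ be $\QQ$ or $\FF_p$. The series
$\sum_i\dim H^i(X,k)\,t^i$ is rational. The order of its pole at $t=1$ is the
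largest rank of a torus if $k=\QQ$, and of an elementary abelian $p$-group if
$k=\FF_p$, contained in a stabilizer of $X$.
\end{corollary}

\begin{proof}
We may assume $X$ connected. Let $R\subseteq H^*(X,\ZZ)$ be as in the theorem.
Then $H^*(X,k)$ is finite over $R\otimes k$, by the Bockstein sequence when
$k=\FF_p$, so the series is rational. If $D$ is one of the subgroups in the
statement, then $H^*(BD,k)$ is finite over $H^*(X,k)$, which bounds the order
of the pole from below by the rank of $D$. Conversely, the stratifications in
the proof of Proposition \ref{criterion} bound the series, coefficient by
coefficient, by a finite sum of shifts of the series of the stacks
$Z_i\times BD_i$. The pole of such a series has order
$\dim_k(\hat D_i\otimes k)$, which is the rank of a subgroup of $D_i$ of the
required kind.
\end{proof}

\begin{example}
Finite generation fails if any of three hypotheses is dropped.

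(1) \emph{Affine stabilizers.} The stack of smooth unpointed curves of genus
one has rational cohomology
$\QQ\oplus\bigoplus_kH^1(SL_2(\ZZ),\Sym^k\QQ^2)$, with the $k$-th summand in
degree $2k+1$ (see \cite{taelman}). It is infinite dimensional, and all
products of classes of positive degree vanish.

(2) \emph{Separated diagonal.} View the line with doubled origin as a group
scheme $G$ over $\Aff^1$. The smooth stack $BG$ is the union of $\GG_m$ and of
a divisor $B(\ZZ/2)$ with trivial normal bundle. By the Gysin sequence, its
integral cohomology is nonzero in infinitely many degrees, while all classes of
positive degree are nilpotent.

(3) \emph{Smoothness.} Let $T$ be the rank two torus over a nodal cubic $C$
whose monodromy is a hyperbolic element of $SL_2(\ZZ)$. Modulo nilpotents,
$H^*(BT,\QQ)$ embeds in the monodromy invariants of $\Sym\QQ^2$, a polynomial
ring in one variable. Yet the Betti numbers are unbounded, because the term
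$H^2(C,\Sym^k\hat T_\QQ)$ of the Leray spectral sequence has dimension $k+1$
and survives.
\end{example}

\section{The stacks of curves with a bounded number of nodes}

From now on Chow rings have rational coefficients. The stack $\fM_{g,n}$ of
prestable curves is smooth, irreducible and locally of finite type, with
separated diagonal. Its stabilizers are affine unless $(g,n)=(1,0)$. Let
$\fM_{g,n}^{\le e}$ be the open substack of curves with at most $e$ nodes. It
is of finite type, and every open substack of finite type is contained in one
of these. The curves with exactly $j$ nodes form a smooth locally closed
substack of codimension $j$. We denote by $\delta_j$ the class of its closure.

\begin{notation}
For an open substack $U\subseteq\fM_{0,n}$, the group $A^d(U)$ is that of
$U\cap\fM_{0,n}^{\le e}$ for any $e\ge d$. It is a quotient of
$A^d(\fM_{0,n})$, which has finite dimension by \cite{bs2}, or by Proposition
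\ref{perfect} below. For $U$, and likewise for other smooth stacks, we write
$$H_U(t)=\sum_{d\ge0}\dim A^d(U)\,t^d.$$

For $n\le 2$ the locus of smooth curves in $\fM_{0,n}$ is $BG_n$, where
$G_0=PGL_2$, $G_1=\GG_a\rtimes\GG_m$ and $G_2=\GG_m$. Its Chow ring is the
polynomial ring on the tautological class $\eta$, where $\eta=\kappa_2$ if
$n=0$, and $\eta=\psi_1$ if $n=1,2$ (\cite{bs2}, Lemma 2.1). For $n\ge3$, all
terms involving $\eta$ below are to be omitted.
\end{notation}

\begin{theorem}\label{curves}
a) If $(g,n)\ne(1,0)$, then $H^*(U,\ZZ)$ is a finitely generated ring for every
open substack $U\subseteq\fM_{g,n}$ of finite type.

b) Let $U\subseteq\fM_{0,n}^{\le e}$ be any open substack. Then $A^*(U)$ is a
finite module over $\QQ[\eta,\delta_1,\dots,\delta_e]$. In particular it is a
finitely generated $\QQ$-algebra, and
$$(1-t^{\deg\eta})\,(1-t)(1-t^2)\cdots(1-t^e)\,H_U(t)$$
is a polynomial.

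c) For $U=\fM_{0,n}^{\le e}$, the classes $\eta,\delta_1,\dots,\delta_e$ are
algebraically independent.
\end{theorem}

\begin{proof}
Part a) is a case of Theorem \ref{main} b). By (\ref{excision}), it is enough
to prove b) for $U=\fM_{0,n}^{\le e}$, which we stratify by the number of
nodes. We choose a bundle $E$ satisfying $(*)$ for $\Lambda=\QQ$ as follows. If
$n\ge3$, smooth curves have no automorphisms, and we take $E=0$. If $n=1,2$, we
take the cotangent line at the first marking, and $\gamma_1=\psi_1$. If $n=0$,
we take the adjoint bundle on $BPGL_2$. Its rational Chern classes $c_1$ and
$c_3$ vanish, and $c_2$ is a multiple of $\kappa_2$. So we may choose
$\gamma_1=\gamma_3=0$, and $\gamma_2$ a multiple of $\kappa_2$.

By Theorem \ref{main} a), $A^*(U)$ is generated over
$\QQ[\eta,\delta_1,\dots,\delta_e]$ in bounded degree. Each $A^d(U)$ has finite
dimension, so this module is finite. The assertion on $H_U$ is the
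Hilbert--Serre theorem.

For c), note that $\fM_{0,n}^{\le e}$ contains a curve with an automorphism
torus $D$ of rank $e+1$ if $n\le2$, and of rank $e$ if $n\ge3$. In the first
case take a chain of $e+1$ lines with the markings at its ends. In the second,
attach a chain of $e$ unmarked lines to a smooth pointed curve. By Theorem
\ref{main}, the polynomial ring $A^*(BD)$ is finite over the ring generated by
our classes. Their number is the rank of $D$, so they satisfy no relation.
\end{proof}

For instance, for $\fM_{0,0}^{\le3}$ we obtain the denominator
$(1-t)(1-t^2)^2(1-t^3)$, which is the one computed in \cite{bs2}.

\section{The Hilbert series of $\fM_{0,n}$ and of its open substacks}

\subsection{A perfect stratification.}

The boundary strata of $\fM_{0,n}$ are indexed by trees $\Gamma$ with $n$
labelled legs. A union of strata is open exactly when its set of trees is
closed under contraction of edges. We write $e(\Gamma)$ for the number of
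edges, and $n(v)$ for the valence of a vertex $v$, legs included.

\begin{definition}
A vertex $v$ is \emph{stable} if $n(v)\ge3$, and a \emph{leaf} if $n(v)=1$. A
tree is \emph{reduced} if no edge joins two stable vertices. The \emph{type} of
a tree is the reduced tree obtained by contracting all such edges. We denote by
$\fM_\tau$ the locus of curves whose tree has type $\tau$.
\end{definition}

Set $w(\Gamma)=\sum_v\max(0,3-n(v))$. Contracting an edge replaces two vertices
of valences $a,b$ by one of valence $a+b-2$. This leaves $w$ unchanged if
$a,b\ge3$, and decreases it strictly otherwise. Moreover
$w(\Gamma)\ge\sum_v(3-n(v))=e(\Gamma)+3-n$. Hence the loci $\{w\le k\}$ are
open and of finite type.

In a versal deformation of a curve with $w=k$, the locus $\{w=k\}$ is the one
where all nodes lying on an unstable component persist. It is smooth, and the
type is constant on it. Thus $\{w=k\}$ is a finite disjoint union of smooth
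stacks $\fM_\tau$, of codimension $e(\tau)$. Cutting the curves at these nodes
gives
\begin{equation}\label{stratum}
\fM_\tau\cong\Big[\Big(\ol M_\tau\times\prod_{v\ \mathrm{unstable}}BG_{n(v)}
\Big)\Big/\Aut\tau\Big],\qquad
\ol M_\tau=\prod_{v\ \mathrm{stable}}\ol M_{0,n(v)}.
\end{equation}

Let $U$ be an open union of strata. Then $U\cap\fM_\tau$ is obtained by
replacing $\ol M_\tau$ in (\ref{stratum}) by an open union of strata $V_\tau$.
Unless $\tau$ is a single vertex of valence $0$, we get
\begin{equation}\label{invariants}
A^*(U\cap\fM_\tau)=\big(A^*(V_\tau)[x_v:\ v\text{ unstable}]\big)^{\Aut\tau}.
\end{equation}
Here $x_v$ is the cotangent class at a half-edge of $v$. If $n(v)=2$, the class
at the other half-edge is $-x_v$. The ring $A^*(V_\tau)$ has finite dimension,
by Keel's description of $\ol M_{0,k}$ \cite{keel}.

\begin{proposition}\label{perfect}
For every open union of strata $U\subseteq\fM_{0,n}$,
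$$H_U(t)=\sum_{\tau\ \mathrm{reduced}}t^{e(\tau)}H_{U\cap\fM_\tau}(t).$$
\end{proposition}

\begin{proof}
Up to sign, the top Chern class of the normal bundle of $\fM_\tau$ is the
product over the edges of the sum of the two cotangent classes. The ends of an
edge are distinct vertices, and one of them at least is unstable. So each
factor is a nonzero linear form in the $x_v$ plus a nilpotent element of
$A^*(V_\tau)$, and is not a zero divisor. By the self-intersection formula, the
push-forward from $U\cap\{w=k\}$ to $U\cap\{w\le k\}$ is injective. The
sequences (\ref{excision}) are therefore short exact. Only finitely many $\tau$
contribute in each degree, and the formula follows by induction on $k$.
\end{proof}

\subsection{The open substacks with boundedly many leaves.}

\begin{theorem}\label{leaves}
For an open union of strata $U\subseteq\fM_{0,n}$, the following are
equivalent:
\begin{enumerate}
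\item the trees of $U$ have a bounded number of leaves;
\item $H_{U'}$ is rational for every open union of strata $U'\subseteq U$.
\end{enumerate}
\end{theorem}

\begin{proof}
Suppose that (1) fails. Contracting all edges which do not end at a leaf, we
see that $U$ contains, for every $k$, the star whose centre carries the $n$
legs and is joined to $k$ leaves. The stars form an open union of strata $U'$,
and they are reduced. If $n+k\ge3$, then $V_\tau=M_{0,n+k}$ is open in an
affine space, and (\ref{invariants}) is the ring of symmetric polynomials in
$k$ variables. By Proposition \ref{perfect}, $H_{U'}$ differs by a rational
function from
$$\sum_{k\ge0}\frac{t^k}{(1-t)\cdots(1-t^k)}=\prod_{i\ge1}\frac1{1-t^i}.$$
This series is not rational, since its radius of convergence is $1$ and its
coefficients grow faster than any polynomial.

Now assume (1). This condition passes to $U'$, so it suffices to treat $U$. We
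set aside the vertex of valence $0$, which contributes $1/(1-t^2)$. We also set
aside the trees all of whose vertices have valence $2$. They contribute the sum
of $t^{k-1}/(1-t)^k$ over an interval of integers $k$, which is rational.

Any other reduced tree $\tau$ is obtained from a tree $\sigma$ without vertices
of valence $2$, by inserting $\ell(a)\ge0$ such vertices on each edge or leg
$a$. The only condition is that $\ell(a)\ge1$ if $a$ joins two stable vertices.
By (1), finitely many $\sigma$ occur. For fixed $\sigma$, the trees $\tau$
correspond to the orbits of $\Aut\sigma$ on the functions $\ell$, and
$\Aut\tau$ is the stabilizer of $\ell$. The variety $\ol M_\tau$ does not
depend on $\ell$. Write $V_\ell$ for $V_\tau$, and $L_\ell$ for the span of the
$x_v$. By (\ref{invariants}) and Molien's formula, $\sigma$ contributes to
$H_U$ the average over $g\in\Aut\sigma$ of the series
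\begin{equation}\label{molien}
\sum_{\ell=g\ell}t^{\,e(\sigma)+\sum_a\ell(a)}\
\frac{\sum_d\tr\big(g\,|\,A^d(V_\ell)\big)\,t^d}{\det(1-tg\,|\,L_\ell)}.
\end{equation}

Since $U$ is open, $V_\ell$ shrinks as $\ell$ grows. Now $\ol M_\tau$ has
finitely many strata, and every set of functions $\ell$ has finitely many
minimal elements. So there is an integer $N$ such that $V_\ell$ depends only on
the numbers $\min(\ell(a),N)$.

The leaves contribute a fixed factor to the determinant. Consider a $g$-orbit
of $m$ edges or legs, on which $\ell$ takes the value $l$. It contributes
$(1-t^m)^l$ if $g^m$ preserves the orientation of these edges. If $g^m$
reverses it, the factor is
$(1-t^{2m})^{\lfloor l/2\rfloor}(1+t^m)^{l-2\lfloor l/2\rfloor}$. Split the sum
(\ref{molien}) according to the values $\min(l,N)$ and the parities of the $l$.
It becomes a finite sum of products of geometric series with rational terms,
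and is therefore rational.
\end{proof}

\subsection{The series of the whole stack.}\label{count}

\begin{notation}
We write $H_n=H_{\fM_{0,n}}$, and
$$y=H_1(t),\qquad u=1-t(1-t)\,y.$$
Let $\rho$ be the radius of convergence of $y$. Let
$\nu_m(q)=\frac1m\sum_{d|m}\mu(m/d)q^d$ be the number of closed points of
degree $m$ of the affine line over $\FF_q$. For a stack $X$ over $\FF_q$, the
number $\#X(\FF_q)\in[0,\infty]$ counts isomorphism classes of objects, each
weighted by the inverse of the order of its automorphism group.
\end{notation}

\begin{lemma}\label{trace}
For every prime power $q$, we have $\#\fM_{0,n}(\FF_q)=q^{n-3}H_n(1/q)$.
\end{lemma}

\begin{proof}
The description (\ref{stratum}) is valid over $\FF_q$, and presents $\fM_\tau$
as the quotient of a smooth projective variety by a linear group. By
\cite{keel} and smooth proper base change, the $\ell$-adic cohomology of
$\ol M_\tau$ is generated by boundary divisors, and is equivariantly isomorphic
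to $A^*(\ol M_\tau)\otimes\QQ_\ell$. The cohomology of $BG_k$ also agrees with
its Chow ring. So the cohomology of $\fM_\tau$ is even. In degree $2d$ it has
dimension $\dim A^d(\fM_\tau)$, and the arithmetic Frobenius acts on it by
$q^{-d}$.

Behrend's trace formula \cite{behrend} expresses the number of points of a
smooth quotient stack $X$ as $q^{\dim X}$ times the alternating trace of the
arithmetic Frobenius. Hence
$\#\fM_\tau(\FF_q)=q^{n-3-e(\tau)}H_{\fM_\tau}(1/q)$. We sum over $\tau$ and
apply Proposition \ref{perfect}.
\end{proof}

\begin{proposition}\label{equation}
We have $1/7\le\rho\le1/3$, and for $0<t<\rho$
\begin{equation}\label{functional}
\log\big((1-t)y\big)=\frac1t\log(1+t^2y)+B(t),
\end{equation}
where
$$B(t)=\sum_{m\ge2}\nu_m(1/t)\log\big(1+t^{2m}H_1(t^m)\big)$$
is analytic in a neighborhood of the segment $[0,\rho]$.
\end{proposition}

\begin{proof}
Put $F(q)=\#\fM_{0,1}(\FF_q)$. In a one-pointed curve over $\FF_q$, the marked
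component is isomorphic to $(\PP^1,\infty)$, which has $q(q-1)$ automorphisms.
The rest of the curve consists of one-pointed curves attached at finitely many
closed points of $\Aff^1$, each defined over the residue field of its point.
Therefore
\begin{equation}\label{recursion}
q(q-1)F(q)=P(q),\qquad\text{where}\quad
P(q)=\prod_{m\ge1}\big(1+F(q^m)\big)^{\nu_m(q)}.
\end{equation}

The same recursion computes the counts of curves whose rooted trees have
bounded height. By induction on the height, these are at most $2q^{-2}$ for all
$q\ge7$, because
$$\frac{1}{q(q-1)}\exp\Big(\sum_{m\ge1}q^m\cdot2q^{-2m}\Big)
\le\frac76\,e^{1/3}q^{-2}<2q^{-2}.$$
So $F(7)$ is finite. On the other hand, (\ref{recursion}) gives
$6F(3)\ge(1+F(3))^3$, which no finite $F(3)\ge 0$ satisfies. The bounds on
$\rho$ follow from Lemma \ref{trace}.

Each term of $B$ is analytic near $[0,\rho]$, since $\rho^m<\rho$ and the
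argument of the logarithm is positive on this segment. The $m$-th term is
$O(|t|^m)$ uniformly, so $B$ is analytic there too. For $t=1/q$ with $q>7$ we
have $F(q)=t^2y$, and (\ref{functional}) is the logarithm of (\ref{recursion}).
Both sides of (\ref{functional}) are analytic on $[0,\rho)$, and the points
$1/q$ accumulate at $0$. So the identity holds on the whole interval.
\end{proof}

\begin{proposition}\label{formulas}
The other series are given by
$$H_0=\frac{1-u^2}{2t(1-t^2)}+\frac t2H_1(t^2),\qquad H_2=\frac yu,$$
and, for $n\ge3$, by the following sum over the stable trees $\sigma$ with $n$
legs:
$$H_n=t^{n-3}\sum_\sigma\Big(\frac{1+t^2y}{u}\Big)^{n+e(\sigma)}
\prod_{v}\bigg(\frac{(1-t)\,y}{(1+t^2y)^{n(v)-1}}
\prod_{j=2}^{n(v)-2}\Big(\frac1t-j\Big)\bigg).$$
\end{proposition}

\begin{proof}
By Lemma \ref{trace}, it suffices to check these identities at $t=1/q$ for
large prime powers $q$. Then $F=F(q)=t^2y$ and $P=P(q)=(1-t)y$. On a line with
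$k$ given rational points, the weighted number of ways to attach unmarked trees
away from these points is $P(1+F)^{1-k}$. For $k=2$, division by the $q-1$
automorphisms of the line gives
$$G=\frac{P}{(q-1)(1+F)}=\frac{ty}{1+t^2y},\qquad
\frac1{1-G}=\frac{1+t^2y}{u}.$$

In a two-pointed curve, the markings are joined by a nonempty chain of such
lines. So $\#\fM_{0,2}(\FF_q)=G/(1-G)$, which gives $H_2$.

For $n\ge3$, the subtree spanned by the legs is a subdivision of a stable tree
$\sigma$. It has no automorphisms, so Frobenius fixes all its vertices and
edges. Each edge or leg of $\sigma$ carries a chain, possibly empty, and
contributes $1/(1-G)$. A vertex of valence $k$ contributes $P(1+F)^{1-k}$ times
$\#M_{0,k}(\FF_q)=\prod_{j=2}^{k-2}(q-j)$. This gives $H_n$.

For $n=0$ we use Otter's identity: for any automorphism of a tree, the number
of fixed vertices, plus the number of fixed edges, minus the number of fixed
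oriented edges, is $1$. Apply it to Frobenius and sum over all curves. As every
smooth curve of genus zero over $\FF_q$ is a line, we find
$$\#\fM_{0,0}(\FF_q)=\frac{P(1+F)}{q^3-q}+\frac{F^2+F(q^2)}2-F^2.$$
Multiplication by $q^3$ gives
$H_0=\frac{2y-t(1-t)y^2}{2(1+t)}+\frac t2H_1(t^2)$, which is the stated
formula.
\end{proof}

These equations determine all the coefficients recursively. For example,
$$H_0=1+t+3t^2+5t^3+13t^4+\cdots,\qquad H_1=1+2t+5t^2+12t^3+32t^4+\cdots.$$

\begin{theorem}\label{whole}
For every $n\ge0$, the Hilbert series of $\fM_{0,n}$ has radius of convergence
$\rho$. Near $\rho$ it is a convergent Laurent series in $s=\sqrt{\rho-t}$, in
which the lowest odd power of $s$ with nonzero coefficient is $s^{3-2n}$. In
particular it is not meromorphic at $\rho$, and it is not a rational function.
\end{theorem}

\begin{proof}
By Proposition \ref{equation} and Lemma A of the Appendix, $u$ is positive on
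$[0,\rho)$, and near $\rho$
$$u=a_1s+a_2s^2+\cdots,\qquad a_1a_2\ne0.$$
The formulas of Proposition \ref{formulas} continue each $H_n$ analytically
along $[0,\rho)$. Since $H_n$ has nonnegative coefficients, its radius of
convergence is at least $\rho$, by Pringsheim's theorem.

In $H_1=(1-u)/(t-t^2)$ the lowest odd power is $s$. In $H_0$, the term
$H_1(t^2)$ is analytic at $\rho$, and $u^2=a_1^2s^2+2a_1a_2s^3+\cdots$. So the
lowest odd power is $s^3$. In $H_2=y/u$ the leading power is $s^{-1}$. For
$n\ge3$, the exponent $n+e(\sigma)$ takes its largest value $2n-3$ exactly at
the trivalent trees. Their coefficients are positive at $\rho$, so the leading
power is $s^{3-2n}$.
\end{proof}

\section*{Appendix. The singularity of the functional equation}

We use Pringsheim's theorem: a power series with nonnegative coefficients and
finite positive radius of convergence $\rho$ has no analytic continuation to a
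neighborhood of $\rho$.

\begin{lemmaA}
Let $y(t)$ be a power series with nonnegative coefficients, with $y(0)=1$ and
radius of convergence $0<\rho<1/2$. Assume that it satisfies
(\ref{functional}) on $(0,\rho)$, for a function $B$ which is analytic at
$\rho$. Then $u=1-t(1-t)y$ is positive on $[0,\rho)$. Near $\rho$ it is a
convergent series $a_1s+a_2s^2+\cdots$ in $s=\sqrt{\rho-t}$, with
$a_1a_2\ne0$.
\end{lemmaA}

\begin{proof}
If $y$ tended to infinity at $\rho$, then dividing (\ref{functional}) by
$\log y$ would give $1=1/\rho$. So the increasing function $y$ has a finite
limit at $\rho$, and so does $u$. Since $1-u=t(1-t)y$ and
$1-tu=(1-t)(1+t^2y)$, equation (\ref{functional}) reads
$$\Phi(t,u):=\frac1t\log(1-tu)-\log(1-u)=\beta(t),$$
where $\beta(t)=\frac1t\log(1-t)-\log t-B(t)$ is analytic at $\rho$. We have
$$\frac{\partial\Phi}{\partial u}=\frac{(1-t)\,u}{(1-u)(1-tu)}.$$
If $u(\rho)\ne0$, the implicit function theorem would continue $u$, and hence
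$y$, analytically across $\rho$. Therefore $u(\rho)=0$.

As $\rho<1/2$, we have $u'\le-t(1-t)y'<0$ on $(0,\rho)$, and $y'$ is
increasing. It follows that $u>0$ on $[0,\rho)$, and that $u\ge c(\rho-t)$ near
$\rho$, for some $c>0$.

Near $(\rho,0)$ we can write $\Phi=v^2$, with
$$v=u\,\sqrt{\frac{1-t}2+\frac{1-t^2}3\,u+\frac{1-t^3}4\,u^2+\cdots}\ .$$
Inversion gives a convergent series $u=a(t)v+b(t)v^2+\cdots$, whose
coefficients are analytic at $\rho$, with $a(\rho)\neq0$ and $b(\rho)\neq0$.
Along our solution $v=\sqrt{\beta(t)}$.

Let $k\ge1$ be the order of vanishing of $\beta$ at $\rho$. The inequality
$u\ge c(\rho-t)$ forces $k\le2$. If $k=2$, then $v$ and $u$ would be analytic
at $\rho$, which is impossible. So $k=1$, and $v=c_1s+c_3s^3+\cdots$ is an odd
series in $s$ with $c_1\ne0$. Since $t=\rho-s^2$, we obtain $a_1=a(\rho)c_1$
and $a_2=b(\rho)c_1^2$. Both are nonzero.
\end{proof}

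\begin{thebibliography}{99}

\bibitem{ahr} J. Alper, J. Hall, D. Rydh, \emph{A Luna \'etale slice theorem
for algebraic stacks}, Ann. of Math. 191 (2020).

\bibitem{ab} M. Atiyah, R. Bott, \emph{The Yang--Mills equations over Riemann
surfaces}, Philos. Trans. Roy. Soc. London Ser. A 308 (1983).

\bibitem{bs1} Y. Bae, J. Schmitt, \emph{Chow rings of stacks of prestable
curves I}, Forum Math. Sigma 10 (2022), arXiv:2012.09887.

\bibitem{bs2} Y. Bae, J. Schmitt, \emph{Chow rings of stacks of prestable
curves II}, J. Reine Angew. Math. 800 (2023), arXiv:2107.09192.

\bibitem{behrend} K. Behrend, \emph{The Lefschetz trace formula for algebraic
stacks}, Invent. Math. 112 (1993).

\bibitem{eg} D. Edidin, W. Graham, \emph{Equivariant intersection theory},
Invent. Math. 131 (1998).

\bibitem{evens} L. Evens, \emph{The cohomology ring of a finite group}, Trans.
Amer. Math. Soc. 101 (1961).

\bibitem{fulghesu} D. Fulghesu, \emph{The Chow ring of the stack of rational
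curves with at most 3 nodes}, Comm. Algebra 38 (2010), arXiv:0901.1209.

\bibitem{gp} E. Getzler, R. Pandharipande, \emph{The Betti numbers of
$\ol{\mathcal M}_{0,n}(r,d)$}, J. Algebraic Geom. 15 (2006).

\bibitem{hr} J. Hall, D. Rydh, \emph{Algebraic groups and compact generation of
their derived categories of representations}, Indiana Univ. Math. J. 64 (2015).

\bibitem{iz} L. Illusie, W. Zheng, \emph{Quotient stacks and equivariant
\'etale cohomology algebras: Quillen's theory revisited}, J. Algebraic Geom. 25
(2016).

\bibitem{keel} S. Keel, \emph{Intersection theory of moduli space of stable
$n$-pointed curves of genus zero}, Trans. Amer. Math. Soc. 330 (1992).

\bibitem{kollar} J. Koll\'ar, \emph{Lectures on resolution of singularities},
Ann. of Math. Studies 166, Princeton, 2007.

\bibitem{kresch} A. Kresch, \emph{Cycle groups for Artin stacks}, Invent. Math.
138 (1999).

\bibitem{kresch2} A. Kresch, \emph{Flattening stratification and the stack of
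partial stabilizations of prestable curves}, Bull. Lond. Math. Soc. 45 (2013).

\bibitem{lmb} G. Laumon, L. Moret-Bailly, \emph{Champs alg\'ebriques},
Springer, 2000.

\bibitem{oesinghaus} J. Oesinghaus, \emph{Quasisymmetric functions and the Chow
ring of the stack of expanded pairs}, Res. Math. Sci. 6 (2019).

\bibitem{otter} R. Otter, \emph{The number of trees}, Ann. of Math. 49 (1948).

\bibitem{quillen} D. Quillen, \emph{The spectrum of an equivariant cohomology
ring I, II}, Ann. of Math. 94 (1971).

\bibitem{taelman} L. Taelman, \emph{Characteristic classes for curves of genus
one}, Michigan Math. J. 64 (2015).

\bibitem{thomason} R. Thomason, \emph{Comparison of equivariant algebraic and
topological $K$-theory}, Duke Math. J. 53 (1986).

\bibitem{totaro} B. Totaro, \emph{The Chow ring of a classifying space}, in
Algebraic $K$-theory (Seattle, 1997), Proc. Sympos. Pure Math. 67, 1999.

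\bibitem{venkov} B. Venkov, \emph{Cohomology algebras for some classifying
spaces}, Dokl. Akad. Nauk SSSR 127 (1959).

\end{thebibliography}

\end{document}
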